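\documentclass[reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,pifont,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{coro}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\varepsilon}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\cE}{\mathcal E}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sS}{\mathsf S}
\newcommand{\wt}{\widetilde}
\newcommand{\Oo}{O^{*}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}

\title{Failure of Yudovich's uniqueness theorem in stratified flows}
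\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that bounded vorticity does not guarantee uniqueness for the unforced 2d inviscid Boussinesq system, even when the initial density is Lipschitz. We construct a compactly supported datum, with continuous vorticity and $C^1$ density and smooth outside one point, which generates a continuum of solutions with uniformly small continuous vorticity. We also find the exact control on the density that restores uniqueness. For a growth function $\Theta$, the bound $\|\nabla\rho(t)\|_{L^p}\lesssim\Theta(p)$ implies uniqueness if and only if $\int^\infty dp/(p+\sqrt{\Theta(p)})$ diverges. The construction is a relay of thin Rayleigh--Taylor unstable layers. Each layer is switched on and off by a strain which is encoded in a small initial vorticity.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

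The Boussinesq system describes an incompressible fluid whose density variations are felt only through buoyancy, and it is a basic model for stratified geophysical flows. In the plane, without viscosity and with conductivity $\kappa\geqslant0$, it reads
\begin{equation}\label{Bk}
\left\{\begin{array}{l}
\partial_tv+v\cdot\nabla v+\nabla\pi=\rho\,e_2,\qquad \Div v=0,\\[1mm]
\partial_t\rho+v\cdot\nabla\rho=\kappa\Delta\rho .
\end{array}\right.\tag{B$_\kappa$}
\end{equation}
With this sign convention, a stratification is unstable where $\partial_2\rho<0$. We are mainly interested in the case $\kappa=0$. In terms of the vorticity $\omega=\partial_1v_2-\partial_2v_1$, the system is then
\begin{equation}\label{B0}
\left\{\begin{array}{l}
\partial_t\omega+v\cdot\nabla\omega=\partial_1\rho,\\[1mm]
\partial_t\rho+v\cdot\nabla\rho=0,\\[1mm]
v=\nabla^\perp\Delta^{-1}\omega,\qquad\nabla^\perp=(-\partial_2,\partial_1).
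\end{array}\right.\tag{B$_0$}
\end{equation}
For constant $\rho$ these are the Euler equations. We first recall what is known for data of Yudovich type.

\smallskip
\ding{202} \textit{Euler equations.} Yudovich \cite{Y63} proved that a bounded integrable vorticity generates a unique global solution, and he later allowed a slow growth of its $L^p$ norms \cite{Y95}. This theorem underlies the theory of smooth and singular vortex patches \cite{Chemin}. For unbounded vorticity uniqueness can fail. This was shown by Vishik \cite{Vishik} with a force, and recently without force by Choi \cite{Choi}, Coiculescu \cite{Coi} and Hou, Qin, Song and Zhang \cite{HQSZ}.

\ding{203} \textit{Boussinesq system with bounded vorticity.} For $\kappa>0$, Yudovich's theorem was extended by Danchin and Paicu \cite{DP}. For $\kappa=0$, smooth solutions exist locally in time and persist as long as $\nabla\rho$ is bounded \cite{CN}. Since $\omega$ and $\nabla\rho$ scale in the same way in space, the natural counterpart of Yudovich's assumption is $\omega_0,\nabla\rho_0\in L^\infty$. Hassainia and Hmidi \cite{HH} obtained local well-posedness for smooth patches, and for singular patches when $\rho_0$ is constant near the singular set. Hmidi, Houamed and Zerguine \cite{HHZ} showed that it is enough for $\nabla\rho_0$ to vanish like a power of the distance to that set. Under a stronger condition of the same kind they obtained estimates uniform in $\kappa$. They asked what happens without such a compatibility condition, and they expected an instability. In these works uniqueness is deduced from a bound on $\nabla\rho$ in $L^\infty_{t,x}$. A conditional Yudovich theory for the density-dependent Euler equations is developed in \cite{Fanelli}.

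\ding{204} \textit{Ill-posedness for the inviscid system.} Ill-posedness of \eqref{B0} in $L^\infty$-based spaces was found by Elgindi and Masmoudi \cite{EM} and strengthened by Bianchini, Hientzsch and Iandoli \cite{BHI}. The space $H^2$ is treated in \cite{BMZ}. These results concern the growth of norms and do not produce two solutions. Non-uniqueness for \eqref{B0} has been obtained by convex integration, see for instance \cite{GK,MNY}, in classes of weak solutions which give no bound on the vorticity. To our knowledge, it has remained open whether a solution with bounded vorticity is determined by its initial datum.

\medskip
\ding{70} \textbf{Aims and main results.} We answer this question in the negative, and we determine how much must be known about the density to recover uniqueness. By a \emph{Yudovich solution} on $[0,T]$ we mean a distributional solution of \eqref{Bk} with $\kappa=0$ such that
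\[
v,\rho\in C([0,T];L^2),\qquad \omega,\rho\in L^\infty([0,T];L^2\cap L^\infty).
\]

\begin{theorem}\label{T1}
Let $\epsilon_0>0$. There exist $\omega_0\in C_c(\RR^2)$ and $\rho_0\in C^1_c(\RR^2)$, smooth outside the origin, with $\|\nabla\rho_0\|_{L^\infty}\leqslant\epsilon_0$ and
\begin{equation}\label{flat}
|\nabla\rho_0(x)|\leqslant C_k\,\big|\log|x|\big|^{-k}\qquad\text{for all }k\in\mathbb N,\ 0<|x|<1,
\end{equation}
for which \eqref{B0} has a continuum of Yudovich solutions on $[0,1]$. Any two of them differ at every time $t\in(0,1]$. For each of them, $\omega$ and $\partial_1\rho$ belong to $C_c([0,1]\times\RR^2)$ and are bounded by $\epsilon_0$. Moreover, for every $t\in[0,1]$, $\rho(t)$ belongs to $C^1_c(\RR^2)$ and $(\omega,\rho)(t)$ is smooth outside the origin.
\end{theorem}

In these solutions $\|\partial_2\rho(t)\|_{L^\infty}$ is finite at each time, but it is unbounded as $t\to0$. Our second result gives the exact size of the density gradient at which uniqueness is lost.

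\begin{theorem}\label{T2}
Let $\Theta:[2,\infty)\to[1,\infty)$ be non-decreasing and of at most polynomial growth, and consider the condition
\begin{equation}\label{class}
\sup_{t\in[0,T]}\ \sup_{p\geqslant2}\ \frac{\|\nabla\rho(t)\|_{L^p}}{\Theta(p)}<\infty .
\end{equation}
\begin{enumerate}
\item Assume that
\begin{equation}\label{osgood}
\int_2^\infty\frac{dp}{p+\sqrt{\Theta(p)}}=\infty .
\end{equation}
Then a Yudovich solution satisfying \eqref{class} is the only Yudovich solution on $[0,T]$ with its initial datum.
\item If \eqref{osgood} fails, the datum and the solutions of Theorem \ref{T1} can be chosen so that all these solutions satisfy \eqref{class} with $T=1$.
\end{enumerate}
\end{theorem}

\begin{remark}\upshape
\begin{enumerate}
\item For $\Theta(p)=p^2\log^\alpha(e+p)$, uniqueness holds exactly when $\alpha\leqslant2$. In particular, it fails among solutions with bounded vorticity and with $\rho\in L^\infty_tW^{1,p}$ for every finite $p$.
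\item The singular set of our datum is one point, and $\nabla\rho_0$ vanishes there at the rate \eqref{flat}. By Theorem \ref{T2}(1), this datum has no Yudovich solution with $\nabla\rho\in L^\infty_t(L^2\cap L^\infty)$ on any time interval. So the conclusions of \cite{HHZ} can fail when the vanishing is only logarithmic. The same is true of the bounds uniform in $\kappa$, see Corollary \ref{C5}.
\item The initial vorticity is not a patch, and $\nabla\rho_0$ is not H\"older continuous. We do not know whether a smoother initial density forces uniqueness of Yudovich solutions.
\end{enumerate}
\end{remark}

Let us describe the proof of non-uniqueness. Its outer scheme is the one used for the Euler equations in \cite{Choi,Coi}. One compares two solutions with finitely many scales, which differ initially only at the smallest one. An instability at each scale excites the next larger scale through its far field, and one passes to the limit by compactness. In those works the growth rates become large because the vorticity does. Here they come from the Rayleigh--Taylor rate $|\partial_2\rho|^{1/2}$. The difficulty is that an instability of rate $\sigma$, left to saturate, creates vorticity of size $\sigma$. Every instability must therefore be stopped in its linear regime, in both solutions, and without a force.

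\smallskip
\textcircled{a} \textit{A prescribed strain.} We show that a small vorticity, spread over many dyadic scales, can produce near the origin a large strain with a prescribed time profile (Lemma \ref{Lring}). We call such a vorticity a \emph{ring}. The $n$-th ring compresses a density \emph{layer}, keeps it unstable during a short time window, and then decompresses it. The argument uses the symmetry of Bahouri and Chemin \cite{BC}, the lemma of Kiselev and \v Sver\'ak \cite{KS}, and Elgindi's idea \cite{Elgindi} of a slow dependence on $\log|x|$.

\textcircled{b} \textit{Thin layers.} A layer is so thin that the flow generated by the other scales does not excite its instability. This is proved with an approximate solution of high order, as in Grenier's method \cite{Grenier}. The fast motion in a layer is a wave packet governed by an ordinary differential equation. The amplification of such waves is also the basis of the blow-up constructions \cite{CLM,ABC}.

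\textcircled{c} \textit{The relay.} In the first solution each layer carries a \emph{decaying} wave, which we obtain by solving backward in time. In the second solution a growing wave in layer $n+1$ generates a quadrupole field of definite sign. This field changes the compression of layer $n$ slightly, so that the decaying wave there acquires a growing component. A shooting argument in one parameter keeps all the amplitudes in the linear regime.

\medskip
\ding{70} \textbf{Outline of the paper.} Section \ref{S2} contains the notation and the estimates on the Biot--Savart law. Theorem \ref{T2}(1) is proved in Section \ref{S3}. Section \ref{S4} is devoted to the construction, which gives Theorem \ref{T1} and Theorem \ref{T2}(2). The consequences for the limit $\kappa\to0$ are drawn in Section \ref{S5}.

\section{Techniques related to symmetric flows}\label{S2}

\subsection{Notation}
\begin{itemize}
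\item We write $v[\omega]=\nabla^\perp\Delta^{-1}\omega$. The Leray projector is $\PP$, and $\nabla Y$ is the Jacobian matrix of a map $Y$.
\item In the construction, all vorticities are odd in $x_1$ and in $x_2$, and all densities are even in $x_1$ and odd in $x_2$. Smooth solutions of \eqref{B0} keep this symmetry. We set
\[
\lambda[\omega]=\frac1\pi\int\frac{y_1y_2}{|y|^4}\,\omega\,dy,\qquad M[\omega]=\int y_1y_2\,\omega\,dy .
\]
\item The construction has levels $n_0\leqslant n\leqslant N$, where $n_0$ is large. The scales of level $n$ are
\[
L_n=100^n,\quad\EE_n=e^{-L_n},\quad R_n=\EE_n^4,\quad r_n=\EE_n^{34},\quad h_n=\EE_n^{50},\quad\eta_n=\frac{h_n}{r_n}=\EE_n^{16}.
\]
Thus $\EE_{n+1}=\EE_n^{100}$ and $R_{n+1}\ll h_n\ll r_n\ll R_n$. The ring will lie at distance about $R_n$ from the origin. The layer will lie at distance about $r_n$ and have thickness about $h_n$. We often drop the index $n$.
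\item Constants $C$ are independent of $n$, $n_0$, $N$ and of the shooting parameter. They may depend on the order of a derivative. We write $X\lessapprox X'$, or $X=\Oo(X')$, when $|X|\leqslant e^{n^C}X'$. We write $X\approx X'$ when $X\lessapprox X'\lessapprox X$. The symbol $O$ has its usual meaning, and $o(1)$ tends to $0$ as $n_0\to\infty$, uniformly in the other parameters. Since $e^{n^C}=\EE_n^{-o(1)}$, any fixed positive power of $\EE_n$ absorbs the factor hidden in $\lessapprox$.
\item At level $n$ we use the norms $\|f\|_s^2=\sum_{|\alpha|\leqslant s}\EE^{2|\alpha|}\|\partial^\alpha f\|_{L^2}^2$. By scaling, for $s\geqslant2$,
\begin{equation}\label{sob}
\|\nabla^jf\|_{L^\infty}\leqslant C\EE^{-1-j}\|f\|_{j+2},\qquad\|f\,\nabla g\|_s\leqslant C\EE^{-2}\|f\|_s\|g\|_{s+1}.
\end{equation}
\end{itemize}

\subsection{The Biot--Savart law under symmetry}
In this subsection $\omega$ is bounded, compactly supported and odd in both variables.

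\begin{lemma}\label{Lfar}
\begin{enumerate}
\item If $\omega=0$ on $\{|y|\leqslant2|x|\}$, then
\[
\Delta^{-1}\omega(x)=-\lambda[\omega]\,x_1x_2+O\Big(|x|^4\int|y|^{-4}|\omega|\,dy\Big).
\]
If $\omega=0$ on $\{|y|\geqslant|x|/2\}$, then
\[
\Delta^{-1}\omega(x)=-M[\omega]\,\frac{x_1x_2}{\pi|x|^4}+O\Big(|x|^{-4}\int|y|^4|\omega|\,dy\Big).
\]
Both expansions can be differentiated, at the cost of a factor $|x|^{-1}$ per derivative.
\item Let $F\in L^2$ be a compactly supported vector field, with $F_i$ even in $x_i$ and odd in the other variable. Then $\|v[\Div F]\|_{L^2}\leqslant\|F\|_{L^2}$. If $F=0$ on $\{|y|\geqslant|x|/2\}$, then
\[
|\nabla^jv[\Div F](x)|\leqslant C|x|^{-3-j}\int|y||F|\,dy .
\]
If $F$ is supported in a union $\mathcal D$ of $J$ dyadic annuli, then
\[
\big\||x|^2v[\Div F]\big\|_{L^2(\mathcal D)}+\int|y||F|\,dy\leqslant CJ\,\big\||x|^2F\big\|_{L^2}.
\]
\end{enumerate}
\end{lemma}

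\begin{proof}
In complex notation, $\log|x-y|=\log|y|-\sum_{k\geqslant1}k^{-1}\operatorname{Re}(x/y)^k$ for $|x|<|y|$, and the roles of $x$ and $y$ are exchanged for $|y|<|x|$. By symmetry, only the even $k\geqslant2$ contribute. This gives (1), and after an integration by parts it gives the pointwise bound in (2). The $L^2$ bound follows from Plancherel's theorem.

Let $F_j$ be the restriction of $F$ to $\mathcal D_j=\{2^j\leqslant|x|<2^{j+1}\}$. Then $\||x|^2v[\Div F_j]\|_{L^2(\mathcal D_k)}\leqslant C\||x|^2F_j\|_{L^2}$ for all $j$ and $k$: use the $L^2$ bound if $k\leqslant j+2$ and the pointwise bound otherwise. The last assertion follows by summation and the Cauchy--Schwarz inequality.
\end{proof}

In the open first quadrant we use the coordinates $(\ell,q)$ defined by $x=e^{-\ell}(e^q,e^{-q})$. Set
\[
\lambda_{<\ell}[\omega]=\frac2\pi\int_{-\infty}^\ell\int_\RR\frac{\omega(\ell',q')}{\cosh^2(2q')}\,dq'd\ell' .
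\]
Then $\lambda_{<\infty}[\omega]=\lambda[\omega]$, and the weight $\cosh^{-2}(2q')$ has integral one. The next lemma is a form of the key lemma of \cite{KS}.

\begin{lemma}\label{LKS}
Let $v=v[\omega]$. At the point with coordinates $(\ell,q)$,
\[
\Big|\frac{v_1}{x_1}-\lambda_{<\ell}[\omega]\Big|+\Big|\frac{v_2}{x_2}+\lambda_{<\ell}[\omega]\Big|\leqslant C(1+|q|)\|\omega\|_{L^\infty}.
\]
\end{lemma}

\begin{proof}
Assume that $\|\omega\|_{L^\infty}=1$, and let $\omega'=\omega\mathbf 1_{\{|y|\geqslant4|x|\}}$. By Lemma \ref{Lfar}, $\nabla v[\omega']=\lambda[\omega']\diag(1,-1)+O(1)$ in the ball of radius $|x|$. In this ball $v[\omega-\omega']$ has the modulus of continuity $Cr(1+\log_+(|x|/r))$. The $i$-th component of each field vanishes on $\{x_i=0\}$. This proves the estimate with $\lambda[\omega']$ in place of $\lambda_{<\ell}[\omega]$. Finally, the condition $|y|\geqslant4|x|$ reads $\ell'\leqslant\ell+O(1+|q|+|q'|)$, so $\lambda[\omega']-\lambda_{<\ell}[\omega]=O(1+|q|)$.
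\end{proof}

\section{Uniqueness under the Osgood condition}\label{S3}

We combine Yudovich's energy method with an Osgood argument of second order. A similar use of a second order structure is made for the Vlasov--Poisson system in \cite{Miot}.

\begin{proof}[Proof of Theorem \ref{T2}(1)]
Let $(v,\rho)$ and $(\wt v,\wt\rho)$ be Yudovich solutions with the same datum, the first one satisfying \eqref{class}. Set $X_1=\|\wt v-v\|_{L^2}$ and $X_2=\|\wt\rho-\rho\|_{L^2}$, and let $p\geqslant4$. Both velocities are bounded and belong to $L^\infty_tH^1$, so the energy identities for the differences are justified by the usual commutator lemma. We have $\|\nabla v\|_{L^p}\leqslant Cp$ and
\[
\|\wt v-v\|_{L^{2p/(p-2)}}\leqslant CX_1^{1-2/p}\leqslant C(X_1+e^{-p}).
\]
Therefore
\[
\dot X_1\leqslant Cp\,(X_1+e^{-p})+X_2,\qquad\dot X_2\leqslant C\,\Theta(p)(X_1+e^{-p}).
\]
Put $\Phi(p)=p+\sqrt{\Theta(p)}$ and $\mathcal H_p=X_1+e^{-p}+X_2/\Phi(p)$. Then $\dot{\mathcal H}_p\leqslant C\Phi(p)\mathcal H_p$.

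Let $p_k=4^k$, and let $T_k$ be the largest time in $[0,T]$ such that $\mathcal H_{p_k}\leqslant e^{-p_k/2}$ on $[0,T_k]$. Since $\Phi$ grows at most polynomially, for large $k$ we have on $[0,T_{k+1}]$
\[
\mathcal H_{p_k}\leqslant e^{-p_k}+\Phi(p_{k+1})\,e^{-2p_k}\leqslant2e^{-p_k}.
\]
Gronwall's lemma gives $T_k\geqslant\min\{T,\,T_{k+1}+c\,p_k/\Phi(p_k)\}$, with $c>0$ independent of $k$. By \eqref{osgood} and the monotonicity of $\Phi$, the series $\sum p_k/\Phi(p_k)$ diverges. Hence $T_k=T$ for all large $k$. Letting $k\to\infty$ we obtain $X_1=X_2=0$.
\end{proof}

\section{Non-uniqueness}\label{S4}

\subsection{General statement and consequences}
Fix $\Theta$ for which \eqref{osgood} fails. For Theorem \ref{T1} one may take $\Theta(p)=p^3$. By monotonicity, $\sum_nL_n\Theta(L_n)^{-1/2}<\infty$. Set $K=20668$ and
\[
\tau_n=\sum_{k\geqslant1}2^{-|n-k|}\Big(\frac1{k^2}+\frac{L_k}{\sqrt{\Theta(L_k)}}\Big),\qquad\sigma_n=\frac{KL_n}{\tau_n}.
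\]
The value of $K$ is chosen so that \eqref{expo} below holds. The sequence $(\tau_n)$ is summable and $\frac12\leqslant\tau_{n+1}/\tau_n\leqslant2$. Thus
\begin{equation}\label{sigma}
\sigma_n\leqslant K\min\big\{n^2L_n,\sqrt{\Theta(L_n)}\big\},\qquad50\leqslant\sigma_{n+1}/\sigma_n\leqslant200,
\end{equation}
and $\sigma_n\geqslant L_n$ for $n\geqslant n_0$. The \emph{window} of level $n$ is $[s_n,t_n]$, where
\[
t_n=(1-K^{-1})\sum_{k\geqslant n}\tau_k,\qquad s_n=t_n-\tau_n .
\]
Consecutive windows overlap, because $t_{n+1}=s_n+\tau_n/K$. For $n\geqslant n_0$, the enlarged window $[s_n-\tau_n/n,\,t_n+\tau_n/n]$ lies in $(t_{n+2},1)$. We choose $P_n\in C^\infty(\RR;[-n^2,0])$ equal to $0$ on the window and to $-n^2$ outside the enlarged window, with $|\dot P_n|\leqslant Cn^5$ and $|\ddot P_n|\leqslant Cn^8$. Finally, let
\[
I=\big[4-\tfrac1{800},\,4+\tfrac1{800}\big].
\]

\begin{theorem}\label{Tgen}
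Let $n_0$ be large enough. For every $N>n_0$ and $\beta\in I$ there are smooth symmetric solutions $(\omega^N,\rho^N)$ and $(\wt\omega^{N,\beta},\wt\rho^{N,\beta})$ of \eqref{B0} on $[0,1]$, the first one independent of $\beta$, with the following properties.
\begin{enumerate}
\item Each of them has the form $\sum_{n=n_0}^N(\zeta_n+\omega_n,\rho_n)$, where
\[
\supp\zeta_n\subset\Big\{\Big|\log\frac{|x|}{R_n}\Big|\leqslant n^{49}\Big\},\qquad\supp(\omega_n,\rho_n)\subset\Big\{\Big|\log\frac{|x|}{r_n}\Big|\leqslant2n^2\Big\},
\]
\begin{equation}\label{bounds}
\|(\zeta_n,\omega_n,\partial_1\rho_n)(t)\|_{L^\infty}\leqslant\frac1n,\qquad\|\nabla\rho_n(t)\|_{L^\infty}\leqslant2\sigma_n^2e^{P_n(t)} .
\end{equation}
For fixed $n$ and $s$, the $H^s$ norms of $\zeta_n,\omega_n,\rho_n$ are bounded uniformly in $t$, $\beta$ and $N>n$.
\item At $t=0$ the two solutions have the same components, except for $(\omega_N,\rho_N)$.
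\item The second solution satisfies $\|v[\wt\omega_{n_0}(t_{n_0})]\|_{L^2}=h_{n_0}^2\,\EE_{n_0}^\beta$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{T1} and Theorem \ref{T2}(2)]
By \eqref{sigma}, $\sigma_n^2e^{-n^2}\leqslant C_kL_n^{-k}$ for every $k$. Hence (1) and a diagonal argument give a subsequence along which $(\omega^N,\rho^N)(0)$ converges in $C^0\times C^1$. The limit $(\omega_0,\rho_0)$ is smooth outside the origin and satisfies \eqref{flat}. By (2), the data of the second solutions have the same limit for every $\beta$.

Fix $\beta$. By (1) and the equations, the components of each level are equicontinuous in $(t,x)$, together with their space derivatives. The contributions of the high levels to $\omega$, $\rho$ and $\partial_1\rho$ are uniformly small. So these three functions converge uniformly along a further subsequence. The vorticities have mean zero and a common compact support, so the velocities converge in $C([0,1];L^2\cap L^\infty)$. The limit is a Yudovich solution with datum $(\omega_0,\rho_0)$, and it satisfies (1) with $N=\infty$ as well as (3). For $n_0$ large it has the regularity and the smallness stated in Theorem \ref{T1}. The support of $\rho_n$ has measure at most $\EE_n$. If $L_j\leqslant p<L_{j+1}$, then \eqref{sigma} gives
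\[
\|\nabla\rho(t)\|_{L^p}\leqslant2\sum_n\sigma_n^2e^{-L_n/p}\leqslant C\sigma_j^2\leqslant C\,\Theta(p).
\]
The same sum is bounded for $p<L_1$, and \eqref{class} follows.

By (3), different values of $\beta$ give solutions which differ at time $t_{n_0}$. By \eqref{bounds}, $\nabla\rho$ is bounded on $[t,1]\times\RR^2$ for each $t>0$. We can thus apply Theorem \ref{T2}(1) forward and backward from any positive time. It follows that two of these solutions cannot agree at any $t\in(0,1]$.
\end{proof}

\subsection{Rings, layers and frames}
Fix an even function $\chi\in C_c^\infty((-2,2))$, equal to $1$ on $[-1,1]$ and non-increasing on $[0,2]$. Fix also $\chi_1\in C_c^\infty((-\frac12,\frac12))$ with $\chi_1\geqslant0$ and $\int\chi_1=1$. The first solution will be prescribed at time $t=1$.

\subsubsection{The rings}
Let $f_n=\dot P_n-\dot P_{n-1}$, with the convention $P_{n_0-1}=0$. Put $\Lambda=n^{16}$ and $z=\Lambda^{-3}(\ell+\log R_n)$. In the first quadrant we set
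\begin{equation}\label{ring}
\zeta_n(1,x)=\frac\pi{2\Lambda^3}\Big[\Lambda\chi'(z)+\chi_1(z)\,f_n\Big(1-\frac q\Lambda\Big)\Big]\,\chi\Big(\frac q{20\Lambda}\Big),
\end{equation}
and we extend this function by oddness. The first term creates the strain $\Lambda$ in the zone $|z|\leqslant1$ and cancels it further inside. This strain sweeps the second term across the diagonal $q=0$, and the second term then generates the strain $f_n(t)$. We write $\mathcal A_n=\{|z|\leqslant3,\ |q|\leqslant50\Lambda\}$. On this set $|\log(|x|/R_n)|\leqslant n^{49}$.

\subsubsection{The layers}
The system \eqref{B0} is invariant when $x$, $v$ and $\rho$ are divided by $h_n$. We describe the layer $(\omega_n,\rho_n)$ in these \emph{local units}. Fix an odd function $\varrho\in C_c^\infty(\RR)$ such that
\[
\varrho(s)=-s\ \text{ on }[-1,1],\qquad|\varrho'|\leqslant1,\qquad\int s\varrho(s)\,ds=0 .
\]
Fix also a nonzero $\phi_0\in C_c^\infty((-1,1)^2)$, odd in its second variable. Define
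\begin{gather*}
\bar\rho(y)=\sigma^2\chi(\eta|y_1|-3)\,\varrho(y_2),\qquad\phi(y)=\phi_0(|y_1|-3/\eta,\,y_2),\\
\varphi=\phi\cos(y_1/\EE),\qquad V=\nabla^\perp\big(\EE\phi\sin(y_1/\EE)\big),\qquad\cW Z=(Z_1V,\,Z_2\varphi)\quad\text{for }Z\in\RR^2 .
\end{gather*}
Then $\nabla\bar\rho=-\sigma^2e_2$ on $\supp\phi$. Moreover, $C^{-1}\leqslant\|\varphi\|_s\leqslant C$ and $\|V-\varphi e_2\|_s\leqslant C\EE$.

Given an area preserving diffeomorphism $Y$, called the \emph{frame}, we represent the layer by the pair $U=(m,\theta)$, where
\[
m=v[\omega_n\circ Y],\qquad\theta=\rho_n\circ Y-\bar\rho .
\]
At $t=1$ we take
\begin{equation}\label{final}
Y(y)=(e^{-n^2}y_1,\,e^{n^2}y_2),\qquad U=\EE^{K+6}\,\cW(-1,1).
\end{equation}

\subsubsection{Runs}
A \emph{run} has two legs. On the backward leg we solve \eqref{B0} from $t=1$ to $t=0$, starting from the sum of \eqref{ring} and \eqref{final} over $n_0\leqslant n\leqslant N$. At $t=0$ we keep all the frames, and we replace layer $N$ by
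\begin{equation}\label{seed}
U=\EE_N^{K+\xi}\,\cW(1,1),\qquad\xi\in[3.9,\,4.1].
\end{equation}
On the forward leg we solve \eqref{B0} from this new datum. Along both legs $\zeta_n$ and $\rho_n$ are transported by the total velocity, and $\omega_n$ is transported with the source $\partial_1\rho_n$. When the two legs are compared, forward quantities carry a tilde and $\delta X=\wt X-X$.

It remains to define the frames along the run. Assume that, for all $n$,
\begin{equation}\label{R1}
\supp\zeta_n\cap\{x_1,x_2\geqslant0\}\subset\mathcal A_n,\qquad\supp(\omega_n,\rho_n)\subset\big\{|\log(|x|/r_n)|\leqslant2n^2\big\}.
\end{equation}
Then $\psi_n=\Delta^{-1}(\omega-\omega_n)$ is harmonic on $\mathcal C_n=\{|\log(|x|/r_n)|\leqslant7n^2\}$. Set
\begin{gather*}
\lambda_n=\lambda\Big[\zeta_n+\sum_{k<n}(\zeta_k+\omega_k)\Big],\\
H=\lambda_n(x_1,-x_2)+\nabla^\perp\Big[\chi\Big(\frac{\log(|x|/r_n)}{3n^2}\Big)\big(\psi_n+\lambda_nx_1x_2\big)\Big].
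\end{gather*}
Near the layer, the total velocity is $H+u$, where $u=v[\omega_n]$. We rewrite $H$ in local units, and we define $Y$ and $b$ along the run by
\[
\partial_tY=H(t,Y),\qquad\dot b=\lambda_nb,
\]
starting from \eqref{final} and from $b=e^{-n^2}$. The frame commutes with the reflections in both axes. An initial part of a run is called \emph{regular} if the solution is smooth there and if, at every level, \eqref{R1} holds together with
\begin{equation}\label{R2}
\|U\|_3\leqslant\EE^3 .
\end{equation}

\subsection{A priori estimates}
All statements of this subsection concern a regular part of a run.

\subsubsection{The strain generated by the rings}

\begin{lemma}\label{Lring}
We have $\lambda_n=\dot P_n+o(1)$ and $\|\nabla v[\zeta_n]\|_{L^\infty}\leqslant n^C$. In the first quadrant, the support of $\zeta_n$ stays in $\{|z|\leqslant\frac52,\ |q|\leqslant46\Lambda\}$.
\end{lemma}

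\begin{proof}
Put $\lambda_{n_0-1}=0$. We show by induction that $\lambda_n-\lambda_{n-1}=f_n+O(n^{-3})$, which gives the first claim by summation. The induction hypothesis is used only through the bound $|\lambda_{n-1}|\leqslant|\dot P_{n-1}|+1\leqslant Cn^5$.

By \eqref{sob} and \eqref{R2}, $\|\omega_k\|_{L^\infty}\leqslant C\EE_k$, so $|\lambda[\omega_k]|\leqslant Ck^2\EE_k$. By Lemma \ref{Lfar}(1) and symmetry, on $\mathcal A_n$ the components other than $\zeta_n$ generate the velocity
\[
\big((\lambda_{n-1}+O(n^{-3}))x_1,\ -(\lambda_{n-1}+O(n^{-3}))x_2\big),
\]
whose gradient is $O(n^5)$. Since $\|\zeta_n\|_{L^\infty}\leqslant C\Lambda^{-2}$, Lemma \ref{LKS} shows that the trajectories in $\mathcal A_n$ satisfy
\begin{equation}\label{traj}
\dot z=O(\Lambda^{-4}),\qquad\dot q=\lambda_{<\ell}[\zeta_n]+O(n^5).
\end{equation}
Let $q_1$ be the value of $q$ on a trajectory at the start of the run. The run lasts for a time at most $2$. So, on every trajectory which has stayed in $\mathcal A_n$,
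\begin{equation}\label{ringt}
\zeta_n=\frac\pi{2\Lambda^3}\Big[\Lambda\chi'(z)+\chi_1(z)f_n\Big(1-\frac{q_1}\Lambda\Big)+O(\Lambda^{-3})\Big]\chi\Big(\frac{q_1}{20\Lambda}\Big).
\end{equation}
This applies on the support of $\zeta_n$. As $d\ell=\Lambda^3dz$ and $\int|\chi'|=2$, we get $|\lambda_{<\ell}[\zeta_n]|\leqslant2\Lambda+Cn^5$, and thus $|\dot q|\leqslant3\Lambda$ in $\mathcal A_n$. Consequently, a trajectory which meets $\{|z|\leqslant\frac52,\ |q|\leqslant40\Lambda\}$ lies in $\mathcal A_n$ during the whole run. The claim on the support follows.

If $|z|\leqslant\frac52$ and $|q|\leqslant\Lambda$, then $|q_1|\leqslant7\Lambda$ and the last factor in \eqref{ringt} equals $1$. The region $|q|>\Lambda$ contributes $O(e^{-\Lambda})$ to $\lambda_{<\ell}[\zeta_n]$. Hence $\lambda_{<\ell}[\zeta_n]=\Lambda\chi(z)+O(n^5)$. By \eqref{traj}, the trajectories which meet $\{|z|\leqslant\frac12,\ |q|\leqslant\Lambda\}$ satisfy $q=q_1+\Lambda(t-1)+O(n^5)$ on both legs. On them,
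\[
f_n(1-q_1/\Lambda)=f_n(t)+O\big(n^8(n^5+|q|)/\Lambda\big).
\]
We insert this in \eqref{ringt} and use $\int\chi'=0$ and $\int\chi_1=1$. This gives $\lambda[\zeta_n]=f_n(t)+O(n^{-3})$ and closes the induction.

Finally, let $X=\log(e+R_n\|\nabla\zeta_n\|_{L^\infty})$. The classical logarithmic estimate gives $\|\nabla v[\zeta_n]\|_{L^\infty}\leqslant C(X+n^{49})$, and then the transport equation gives $|\dot X|\leqslant C(X+n^{49})$. Since $X\leqslant n^C$ at the start of the run, Gronwall's lemma concludes the proof.
\end{proof}

It follows that $\log b=P_n+o(1)$. In particular $b\approx1$. Also $\sqrt b\leqslant2$ at all times, and $\sqrt b\geqslant\frac12$ on the window. The growth rate of the layer is $\sigma\sqrt b$. On each leg we let $\Sigma$ be its primitive, normalized by $\Sigma(0)=0$. Until the backward leg is known to reach $t=0$, only increments of $\Sigma$ are used. By the choice of $P_n$, for $t'\leqslant t$,
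\begin{equation}\label{Sig}
\Sigma(t)-\Sigma(t')=\sigma\,\big|[t',t]\cap[s_n,t_n]\big|+o(1)L_n .
\end{equation}
Thus $e^{\Sigma(t_{n+1})}=\EE^{-1+o(1)}$, and $e^{\Sigma(t)}=\EE^{-K+o(1)}$ for $t\geqslant t_n$.

\subsubsection{Dynamics of one layer}
We work in local units. Since $(r_n/R_n)^2=\EE^{60}$ and $(R_{n+1}/r_n)^4\leqslant\EE^{60}$, Lemma \ref{Lfar}(1) and Gronwall's lemma give
\begin{equation}\label{frame}
\big|\nabla^j\big(H-\lambda_n(x_1,-x_2)\big)\big|+\big|\nabla^j\big(Y-(by_1,y_2/b)\big)\big|\lessapprox\EE^{60}\eta^{j-1},\qquad j\geqslant0,
\end{equation}
and the analogous bound for $Y^{-1}$. Let $G=(\nabla Y)^T\nabla Y$. For a vector field $F$, put
\[
\sS_YF=\PP\big[\big((\nabla Y)^{-T}F\big)\circ Y^{-1}\big],\qquad\sB_YF=(\nabla Y)^{-1}(\sS_YF)\circ Y .
\]
These operators have norm $\lessapprox1$ for $\|\cdot\|_s$. The field $\sB_YF$ is the unique divergence-free $w\in L^2$ such that $Gw-F$ is a gradient. We have $u=\sS_Ym$ and $m=\PP[(\nabla Y)^T(u\circ Y)]$. Composing the equations of the layer with $Y$, we obtain
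\begin{equation}\label{eqU}
\partial_tU=\cN_Y(U):=\Big(\PP\big[(\bar\rho+\theta)\nabla Y_2-(\curl m)\,w^\perp\big],\ -w\cdot\nabla(\bar\rho+\theta)\Big),\qquad w=\sB_Ym .
\end{equation}

By \eqref{sob} and \eqref{R2}, $\|w\|_{L^\infty}\lessapprox\EE^2$. So, in the variable $y$, the support of the layer stays within distance $1$ of $\supp\bar\rho$. Together with \eqref{frame} and Lemma \ref{Lring}, this shows that both inclusions in \eqref{R1} hold with room to spare. Next, the function $\bar\rho_t=\bar\rho\circ Y^{-1}$ satisfies
\begin{equation}\label{rhobar}
|\nabla\bar\rho_t|\leqslant\sigma^2b+\EE,\qquad|\partial_1^i\partial_2^j\bar\rho_t|\lessapprox\eta^i,
\end{equation}
while $\nabla u$ and $\nabla(\theta\circ Y^{-1})$ are $\Oo(\EE)$. Thus \eqref{bounds} holds on a regular part of a run, and $\nabla v$ and $\nabla\rho$ are bounded there. The local theory \cite{CN} now gives the following \emph{continuation principle}: a run remains regular as long as \eqref{R2} can be improved to a strict inequality at every level.

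We shall use an elementary estimate. If $f$ is odd in $x_2$ and supported in $\{|x_1|\lessapprox\eta^{-1},\ |x_2|\lessapprox1\}$, then $f=\partial_2g$ with $g$ supported in a set of the same form. Therefore
\begin{equation}\label{thin}
\|f\|_s+\|v[f]\|_s\lessapprox\eta^{-1/2}\|f\|_{W^{s,\infty}} .
\end{equation}
Since $\curl(\bar\rho\nabla Y_2)=(\partial_1\bar\rho_t)\circ Y$ and $\eta^{1/2}=\EE^8$, we deduce that
\begin{equation}\label{N0}
\|\cN_Y(0)\|_s+\|\PP(\bar\rho e_2)\|_s\lessapprox\EE^8 .
\end{equation}
By \eqref{frame}, $\|V-G(b^2V)\|_s\lessapprox\EE$. Hence
\begin{equation}\label{BV}
\|\sB_YV-b^2V\|_s+\|\PP(\varphi\nabla Y_2)-b^{-1}V\|_s\lessapprox\EE .
\end{equation}
We use \eqref{BV} for the linear terms of $\cN_Y$ and \eqref{sob} for the quadratic ones. For $s\geqslant2$, any pair $U'$ and any $Z\in\RR^2$ with $\|U'\|_{s+1}+|Z|\leqslant\EE^3$, this gives
\begin{equation}\label{Nwave}
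\|\cN_Y(U'+\cW Z)-\cN_Y(U')-\cW\sA Z\|_s\lessapprox\EE|Z|,\qquad\sA=\begin{pmatrix}0&b^{-1}\\ \sigma^2b^2&0\end{pmatrix}.
\end{equation}

If $\dot Z=\sA Z$, then $X=\sigma b^{3/2}Z_1$ satisfies $\dot X=\frac32\lambda_nX+\dot\Sigma Z_2$ and $\dot Z_2=\dot\Sigma X$. Recall that $|\lambda_n|\leqslant Cn^5$. So every solution satisfies $|Z(t)|\lessapprox e^{|\Sigma(t)-\Sigma(t_0)|}|Z(t_0)|$. The cone $\{Z_1Z_2\geqslant0\}$ is invariant forward in time, and $|Z_1|$ is non-decreasing in it. The system for $(X,Z_2)$ is cooperative, and so is the system for $(-X,Z_2)$ in reversed time. By comparison, if $c>0$ and
\begin{equation}\label{Zdata}
\text{either}\quad t_0=0,\ Z(0)=c(1,1),\qquad\text{or}\quad t_0=1,\ Z(1)=c(-1,1),
\end{equation}
then both components keep their signs, and
\begin{equation}\label{Zsize}
|Z_1(t)|\approx|Z_2(t)|\approx c\,e^{|\Sigma(t)-\Sigma(t_0)|}.
\end{equation}
The next lemma shows that errors grow no faster than these waves.

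\begin{lemma}\label{Lstab}
Let $s\in\{3,4\}$. Let $U^a=(m^a,\theta^a)$ be smooth, with $\Div m^a=0$, with $\curl m^a$ and $\theta^a$ compactly supported, and with $\|U^a\|_{s+1}\leqslant\EE^3$. Set $\mathcal R=\partial_tU^a-\cN_Y(U^a)$. Then, for $t_0$ and $t$ on the same leg,
\[
\|(U-U^a)(t)\|_s\lessapprox e^{|\Sigma(t)-\Sigma(t_0)|}\|(U-U^a)(t_0)\|_s+\Big|\int_{t_0}^te^{|\Sigma(t)-\Sigma(t')|}\|\mathcal R(t')\|_s\,dt'\Big| .
\]
\end{lemma}

\begin{proof}
Put $u^a=\sS_Ym^a$, $u'=u-u^a$ and $\theta'=(\theta-\theta^a)\circ Y^{-1}$. Then $\|u'\|_s+\|\theta'\|_s\approx\|U-U^a\|_s$, and
\begin{align*}
(\partial_t+(H+u)\cdot\nabla)u'+\nabla\pi'&=\theta'e_2-(\nabla H)^Tu'-u'\cdot\nabla u^a-\sS_Y\mathcal R_1,\\
(\partial_t+(H+u)\cdot\nabla)\theta'&=-u'\cdot\nabla\bar\rho_t-u'\cdot\nabla(\theta^a\circ Y^{-1})-\mathcal R_2\circ Y^{-1}.
\end{align*}
We perform the energy estimate in $\|\cdot\|_s$. By \eqref{frame}, the terms containing $H$ contribute $Cn^5\|u'\|_s$ in the first equation and $Cn^5\|\theta'\|_s$ in the second. Write $u=u^a+u'$. By \eqref{sob} and the standard tame commutator estimate, all the quadratic terms contribute
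\[
\Oo\big(\EE^{-2}(\|U^a\|_{s+1}+\|U-U^a\|_3)\big)(\|u'\|_s+\|\theta'\|_s)=\Oo(\EE)(\|u'\|_s+\|\theta'\|_s).
\]
Each derivative falling on $\nabla\bar\rho_t$ comes with a factor $\EE$. So \eqref{rhobar} gives $\|u'\cdot\nabla\bar\rho_t\|_s\leqslant(\sigma^2b+\Oo(\EE))\|u'\|_s$. Therefore $\mathcal H=\sigma\sqrt b\,\|u'\|_s+\|\theta'\|_s$ satisfies
\[
|\dot{\mathcal H}|\leqslant(\sigma\sqrt b+Cn^5)\mathcal H+e^{n^C}\|\mathcal R\|_s ,
\]
and the result follows from Gronwall's lemma.
\end{proof}

The residual \eqref{N0} of the unperturbed layer is much too large to be multiplied by $\EE^{-K}$. Since the layer is thin, we can correct it to any order.

\begin{lemma}\label{Lslow}
Let $t_0\in\{0,1\}$ be the starting time of a leg. There is $U^\flat$ with $U^\flat(t_0)=0$ and
\[
\|U^\flat\|_5\lessapprox\EE^8,\qquad\|\partial_tU^\flat-\cN_Y(U^\flat)\|_4\leqslant\EE^{2K}.
\]
\end{lemma}

\begin{proof}
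Say that $f(t,x)$ has \emph{size} $\alpha$ if it is supported in $Y(t,\supp\bar\rho)$ and $|\partial_1^i\partial_2^jf|\lessapprox\alpha\eta^i$ for all $i,j$. Only boundedly many derivatives will be used. By \eqref{rhobar}, $\bar\rho_t$ has size $1$. Let $D_t=\partial_t+H\cdot\nabla$, and let $f$ have size $\alpha$. We use three rules.
\begin{itemize}
\item The function $\partial_1f$ has size $\eta\alpha$.
\item The solution of $D_tg=f$, $g(t_0)=0$, has size $\alpha$. Indeed, by \eqref{frame}, all derivatives of $Y^{\pm1}$ are $\lessapprox1$ in the coordinates $(\eta x_1,x_2)$.
\item If $g$ has size $\alpha'$, then $v[g]\cdot\nabla f$ has size $\alpha\alpha'$. To see this, put all derivatives on $g$ in the formula $\psi=\frac1{2\pi}\log|\cdot|*g$. As $\log(1/\eta)\lessapprox1$, we get $|\partial_1^i\partial_2^j\psi|\lessapprox\alpha'\eta^{i-1}$ on the support of $f$. Each term of $v[g]\cdot\nabla f=\partial_1\psi\,\partial_2f-\partial_2\psi\,\partial_1f$ contains one derivative $\partial_1$, which compensates the factor $\eta^{-1}$.
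\end{itemize}
Set $\omega^{(0)}=\vartheta^{(0)}=0$ and solve, with zero data at $t_0$,
\begin{align*}
D_t\vartheta^{(k+1)}&=-v[\omega^{(k)}]\cdot\nabla(\bar\rho_t+\vartheta^{(k)}),\\
D_t\omega^{(k+1)}&=\partial_1(\bar\rho_t+\vartheta^{(k+1)})-v[\omega^{(k)}]\cdot\nabla\omega^{(k)} .
\end{align*}
The iterates are symmetric and $\vartheta^{(1)}=0$. By induction, $\omega^{(k)}$ and $\vartheta^{(k)}$ have size $\eta$, the difference $\vartheta^{(k+1)}-\vartheta^{(k)}$ has size $\eta^k$, and $\omega^{(k+1)}-\omega^{(k)}$ has size $\eta^{k+1}$. Thus $(\omega^{(K)},\bar\rho_t+\vartheta^{(K)})$ solves the equations of the layer up to errors of size $\eta^K$. By \eqref{thin}, the pair $U^\flat=(v[\omega^{(K)}\circ Y],\vartheta^{(K)}\circ Y)$ has the required properties.
\end{proof}

\begin{proposition}\label{Pwave}
Let $Z$ solve $\dot Z=\sA Z$ with the data \eqref{Zdata}, where $\EE^{K+6}\leqslant c\leqslant\EE^{K+7/2}$. If $U(t_0)=\cW Z(t_0)$, then on the leg starting at $t_0$,
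\[
\|U-\cW Z\|_4\lessapprox\EE^8+\EE|Z| .
\]
\end{proposition}

\begin{proof}
Take $U^a=U^\flat+\cW Z$. By \eqref{Sig} and \eqref{Zsize}, $\|U^a\|_5\leqslant\EE^3$. By \eqref{Nwave} and Lemma \ref{Lslow}, its residual satisfies $\|\mathcal R\|_4\lessapprox\EE|Z|$. Lemma \ref{Lstab} and \eqref{Zsize} give $\|U-U^a\|_4\lessapprox\EE|Z|$.
\end{proof}

We apply this proposition to the data \eqref{final}. It improves \eqref{R2} at every level, so the backward leg is regular down to $t=0$. From now on, symbols without a tilde refer to this leg. Let $Z^-$ be the solution of $\dot Z=\sA Z$ with $Z^-(1)=\EE^{K+6}(-1,1)$. We have
\begin{equation}\label{ref}
\begin{gathered}
-Z_1^-\approx Z_2^-\approx\nu e^{-\Sigma},\qquad\nu:=\EE^{K+6}e^{\Sigma(1)}=\EE^{6+o(1)},\\
\|U-\cW Z^-\|_4\lessapprox\EE^8+\EE\nu e^{-\Sigma},\qquad\|U\|_4\lessapprox\nu .
\end{gathered}
\end{equation}
On the forward leg, we apply Lemma \ref{Lstab} with $U^a=0$ and use \eqref{Sig} and \eqref{N0}. This gives
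\begin{equation}\label{quiet}
\|\wt U(t)\|_3\leqslant\EE^4\qquad\text{at any level }n<N,\text{ for }t\leqslant t_{n+1}.
\end{equation}

\subsubsection{The quadrupole moment of an excited layer}
Put $\gamma=10^{-4}$.

\begin{definition}\label{Dexc}
Suppose that the forward leg is regular on $[0,t_n]$. Define the exponent $\beta_n$ by $\|\wt u(t_n)\|_{L^2}=\EE^{\beta_n}$, in local units. Layer $n$ is \emph{excited} if $\beta_n\in[\frac72,\frac92]$ and there is a piecewise continuous $Z:[0,t_n]\to\{Z_1Z_2\geqslant0\}$ such that
\[
\|\wt U-\cW Z\|_3\leqslant\EE^{\beta_n+3/4},\qquad|Z(t)|\leqslant\EE^{\beta_n-\gamma}e^{-\sigma(t_n-t)/2},\qquad|Z_1(t_n)|\geqslant\EE^{\beta_n+\gamma}.
\]
\end{definition}

\begin{lemma}\label{Lemit}
Suppose that the forward leg is regular on $[0,T]$, with $T\geqslant t_n$, and that layer $n$ is excited. Then $\|\wt U\|_3\leqslant\EE^{3.4}$ on $[0,T]$. Moreover, in local units,
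\[
M[\delta\omega_n](t)=-a_n(t)+O(\EE^{2\beta_n+1/2}),
\]
where $a_n$ is continuous and non-decreasing, $a_n(0)=0$, and
\[
a_n(t)\leqslant\EE^{2\beta_n-3\gamma}e^{-\sigma(t_n-t)_+},\qquad a_n(t)\geqslant\EE^{2\beta_n+3\gamma}\ \text{ for }t\geqslant t_n+1/\sigma .
\]
\end{lemma}

\begin{proof}
Continue $Z$ beyond $t_n$ by $\dot Z=\wt\sA Z$. It stays in the cone, $|Z_1|$ does not decrease, and $|Z|\leqslant\EE^{\beta_n-\gamma-o(1)}$ by \eqref{Sig}. Apply Lemma \ref{Lstab} from $t_n$ with $U^a=\cW Z$. By \eqref{N0} and \eqref{Nwave}, we obtain
\begin{equation}\label{close}
\|\wt U-\cW Z\|_3\leqslant\EE^{\beta_n+0.7}\qquad\text{on }[0,T].
\end{equation}
This proves the first claim.

On either leg, let $M=M[\omega_n]$ and $\Pi=\int y_2\theta\,dy$. The equations give
\[
\dot M=\int\omega_n\,(H+u)\cdot(x_2,x_1)\,dx-\int x_2\rho_n\,dx,\qquad\dot\Pi=\int w_2(\bar\rho+\theta)\,dy .
\]
The linear part of $H$ does not contribute to $\dot M$. By \eqref{frame}, the rest of $H$ contributes $\Oo(\EE^{60}\eta^{-3})=\Oo(\EE^{12})$. An integration by parts gives $\int\omega_nu\cdot(x_2,x_1)\,dx=\int(u_1^2-u_2^2)\,dx$. Since $\int y_2\bar\rho\,dy=0$, we have $\int x_2\rho_n\,dx=\Pi/b+\Oo(\EE^{12})$. Finally, $\int w_2\bar\rho\,dy=\int w\cdot\PP(\bar\rho e_2)\,dy=\Oo(\EE^{11})$ by \eqref{N0} and \eqref{R2}. Hence
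\begin{equation}\label{moments}
\dot M=\int(u_1^2-u_2^2)\,dx-\frac\Pi b+\Oo(\EE^{11}),\qquad\dot\Pi=\int w_2\theta\,dy+\Oo(\EE^{11}).
\end{equation}
By \eqref{final} and \eqref{ref}, it follows that $|M|+|\Pi|\lessapprox\EE^{11}$ on the backward leg. The same bound holds at the start of the forward leg. For $n=N$ this is read off \eqref{seed}.

On the forward leg, \eqref{BV} and \eqref{close} give
\[
\wt w=\wt b^{\,2}Z_1\varphi e_2,\qquad\wt u\circ\wt Y=\wt bZ_1\varphi e_2,\qquad\wt\theta=Z_2\varphi,
\]
up to errors $\Oo(\EE^{\beta_n+0.7})$ in $L^2$. So \eqref{moments} yields the stated formula with
\[
a_n(t)=\|\varphi\|_{L^2}^2\int_0^t\Big(\wt b^{\,2}Z_1^2(t')+\wt b^{-1}(t')\int_0^{t'}\wt b^{\,2}Z_1Z_2\,dt''\Big)dt' .
\]
Both terms in the integrand are non-negative, and the bounds on $a_n$ follow from those on $Z$.
\end{proof}

\subsubsection{The field felt by the next layer}
Fix $n<N$, and suppose that the forward leg is regular on $[0,T]$. In the original units, define
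\begin{gather*}
D(t)=\sup_{[0,t]}\Big(|\delta\lambda_n|+r_n^{-1}\|v[\delta\omega-\delta\omega_n]\|_{L^\infty(\mathcal C_n)}\Big),\\
Q(t)=\int_0^t\partial_1\delta H_1\big(t',3b(t')r_n,0\big)\,dt' .
\end{gather*}
Thus $D$ measures the change of the surrounding flow, and $Q$ is the additional compression at the location of the wave. We also set $E(t)=\sup_{[0,t]}\|\wt U-U\|_3$.

\begin{lemma}\label{Lframe}
If $D\leqslant\EE$, then $|Q|\lessapprox D$, $|\wt\Sigma-\Sigma|\leqslant1$, $|\wt\sA-\sA|\lessapprox\EE$, and
\begin{gather}
\|\cN_{\wt Y}(U)-\cN_Y(U)-Q\,\cW\sA'Z^-\|_3\lessapprox D\,(\EE^8+\EE\nu e^{-\Sigma}),\qquad\sA'=\begin{pmatrix}0&-b^{-1}\\2\sigma^2b^2&0\end{pmatrix},\label{Ndiff}\\
\|\delta\omega_n\|_{L^\infty}\lessapprox\EE^{-16}(E+D).\label{domega}
\end{gather}
\end{lemma}

\begin{proof}
The bounds on $\wt\Sigma$ and $\wt\sA$ follow from $|\log(\wt b/b)|\leqslant D$. We now use local units. Interior estimates for harmonic functions give $|\delta H|\lessapprox D|x|$ and $|\nabla^j\delta H|\lessapprox D\eta^{j-1}$ for $j\geqslant1$. In particular $|Q|\lessapprox D$. Both $H$ and $\wt H$ are linear outside a ball of radius $\approx\eta^{-1}$, and $\delta Y(0)=0$. So Gronwall's lemma gives
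\begin{equation}\label{dY}
|\delta Y|\lessapprox D|y|,\qquad|\nabla^j\delta Y|\lessapprox D\eta^{j-1}\quad(j\geqslant1).
\end{equation}
If $y\in\supp\phi$, then $\wt Y(y)$ is at distance $\Oo(1+D/\eta)$ from one of the points $(\pm3b/\eta,0)$. By symmetry, $\nabla\delta H=\dot Q\diag(1,-1)$ at these points. Hence, on $\supp\phi$,
\[
\partial_t\nabla\delta Y=\lambda_n\diag(1,-1)\nabla\delta Y+\dot Q\diag(b,-b^{-1})+\Oo(\EE D).
\]
This gives $\nabla\delta Y=Q\diag(b,-b^{-1})+\Oo(\EE D)$ on $\supp\phi$. With \eqref{dY}, we deduce that
\begin{equation}\label{dG}
\|\varphi\nabla\delta Y_2+Qb^{-1}V\|_4+\|\delta G\,(b^2V)+2QV\|_4\lessapprox\EE D .
\end{equation}
The characterization of $\sB_Y$ shows that $\sB_{\wt Y}m-\sB_Ym=-\sB_{\wt Y}(\delta G\,\sB_Ym)$. So \eqref{BV}, \eqref{ref}, \eqref{dY} and \eqref{dG} give
\[
\sB_{\wt Y}m-\sB_Ym=2Qb^2Z_1^-V,\qquad\PP(\theta\nabla\delta Y_2)=-Qb^{-1}Z_2^-V,
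\]
up to errors bounded in $\|\cdot\|_4$ by the right-hand side of \eqref{Ndiff}. Inserted in \eqref{eqU}, these two terms produce $Q\cW\sA'Z^-$. The quadratic terms change by $\Oo(\EE^{-2}D\nu^2)$, which is $O(\EE^8D)$. The only remaining term is
\[
\PP(\bar\rho\nabla\delta Y_2)=v[\partial_1\bar\rho\,\partial_2\delta Y_2-\partial_2\bar\rho\,\partial_1\delta Y_2].
\]
As $\partial_1\delta Y_2$ is odd in $y_2$, \eqref{dY} shows that the function in brackets and its derivatives are $\Oo(\eta D)$. By \eqref{thin}, this term is $\Oo(\EE^8D)$. This proves \eqref{Ndiff}.

Finally, $\delta\omega_n\circ\wt Y=\curl(\wt m-m)+\omega_n\circ Y-\omega_n\circ\wt Y$. By \eqref{sob} and \eqref{ref}, $\|\nabla\omega_n\|_{L^\infty}\leqslant1$. Thus \eqref{domega} follows from \eqref{sob} and \eqref{dY}.
\end{proof}

Assume now that $t_{n+1}\leqslant T\leqslant t_n$, and that layer $n+1$ is excited with $\beta_{n+1}\in I$. Symbols without an index still refer to level $n$. Define
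\[
A(t)=(h_{n+1}/r_n)^4a_{n+1}(t),\qquad A_*=(h_{n+1}/r_n)^4\EE_{n+1}^{2\beta_{n+1}}=\EE^{19864+200\beta_{n+1}},
\]
and put $A=0$ for negative times. By the choice of $K$,
\begin{equation}\label{expo}
A_*\,\EE^{8-K}=\EE^{\beta'},\qquad\beta':=4+200(\beta_{n+1}-4)\in[3.75,\,4.25].
\end{equation}
Lemma \ref{Lemit} and \eqref{sigma} give
\begin{equation}\label{Abound}
A(t)\leqslant\EE^{-0.03}A_*e^{-50\sigma(t_{n+1}-t)_+},\qquad A(t)\geqslant\EE^{0.03}A_*\ \text{ for }t\geqslant t_{n+1}+1/\sigma .
\end{equation}
The field of layer $n+1$ must cross ring $n+1$ before it reaches layer $n$. The next lemma shows that the ring reacts too slowly to change its sign.

\begin{lemma}\label{Lfield}
Let $\cE=\EE^{50}A_*+\EE^{100}E$. On $[0,T]$ we have $D\leqslant\EE$, $D\lessapprox A+\cE$, and
\begin{equation}\label{Qlow}
Q(t)\geqslant e^{-n^C}\int_0^tA\,dt'-e^{n^C}\big(A(t-\sigma^{-1/2})+\cE(t)\big).
\end{equation}
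\end{lemma}

\begin{proof}
We use the original units. Write $\omega=\omega^{\rm in}+\zeta_{n+1}+\omega_n+\omega^{\rm out}$, where
\[
\omega^{\rm in}=\omega_{n+1}+\sum_{k\geqslant n+2}(\zeta_k+\omega_k),\qquad\omega^{\rm out}=\zeta_n+\sum_{k<n}(\zeta_k+\omega_k),
\]
and let $\rho^{\rm out}=\sum_{k<n}\rho_k$. Set
\[
d(t)=\sup_{[0,t]}\|\delta\omega_n\|_{L^\infty},\qquad g(t)=\sup_{[0,t]}\|\nabla v[\delta\omega^{\rm out}]\|_{L^\infty(|x|\leqslant r_ne^{7n^2})}.
\]
By Lemma \ref{Lfar}(1), $|v[\delta\omega_n]|\lessapprox d|x|$ on ring $n+1$, and $|v[\delta\omega_n]|\lessapprox dr_n^4|x|^{-3}$ on the outer components. The same lemma, together with the Lipschitz bounds for the levels up to $n+1$, shows that
\begin{equation}\label{lip}
|\nabla v(x)|+|v(x)|/|x|\leqslant n^C\qquad\text{for }|x|\geqslant h_{n+1}.
\end{equation}

$\bullet$ \textit{Inner components.} We apply Lemma \ref{Lfar}(1) and Lemma \ref{Lemit}. On and outside ring $n+1$, the remainder in the expansion of the velocity of layer $n+1$ is $\Oo(h_{n+1}^4\EE_{n+1}^{12}|x|^{-3})$. The levels $k\geqslant n+2$ contribute $\Oo(R_{n+2}^4|x|^{-3})$, which is smaller. Thus, in this region,
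\begin{equation}\label{inner}
v[\delta\omega^{\rm in}]=r_n^4\Big(A\,\nabla^\perp\frac{x_1x_2}{\pi|x|^4}+O\big(\EE^{50}A_*|x|^{-3}\big)\Big),
\end{equation}
and this formula can be differentiated in $x$.

$\bullet$ \textit{Ring $n+1$.} We have $\delta\zeta_{n+1}=\Div F$, where
\[
\partial_tF+v\cdot\nabla F-F\cdot\nabla v=-\wt\zeta_{n+1}\,\delta v,\qquad F(0)=0 .
\]
By \eqref{lip}, $F$ is supported in $\{|x|\approx R_{n+1}\}$, a union of $n^C$ dyadic annuli. Put $f(t)=r_n^{-4}\sup_{[0,t]}\||x|^2F\|_{L^2}$. We perform the weighted $L^2$ estimate, using \eqref{lip} and \eqref{inner}, and using Lemma \ref{Lfar}(2) for the part $v[\Div F]$ of $\delta v$. Since $(R_{n+1}/r_n)^4\leqslant\EE^{119}$, we obtain, for some $\mu=n^C$,
\begin{equation}\label{fest}
f(t)\leqslant\mu\int_0^te^{\mu(t-t')}A(t')\,dt'+\Oo\big(\EE^{50}A_*+\EE^{119}(d+g)\big).
\end{equation}
On and outside $\mathcal C_n$, Lemma \ref{Lfar}(2) also gives
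\begin{equation}\label{ringfield}
|\nabla^jv[\delta\zeta_{n+1}]|\leqslant n^Cf\,r_n^4|x|^{-3-j}.
\end{equation}

$\bullet$ \textit{Outer components.} Similarly $\delta\omega^{\rm out}=\Div F'$, where, with zero initial data,
\begin{align*}
\partial_tF'+v\cdot\nabla F'-F'\cdot\nabla v&=-\wt\omega^{\rm out}\delta v+\delta\rho^{\rm out}e_1,\\
(\partial_t+v\cdot\nabla)\delta\rho^{\rm out}&=-\delta v\cdot\nabla\wt\rho^{\rm out}.
\end{align*}
These functions are supported in $\{|x|\gtrapprox R_n\}$. Let $\mathcal F$ be the $L^2$ norm of $\delta v-v[\Div F']$ on this set. The previous bounds give $\mathcal F\lessapprox r_n^4R_n^{-2}(A+\EE^{50}A_*+f+d)$. The norms $X_1=\|F'\|_{L^2}$ and $X_2=\|\delta\rho^{\rm out}\|_{L^2}$ satisfy
\[
\dot X_1\leqslant n^CX_1+X_2+\mathcal F,\qquad\dot X_2\leqslant\|\nabla\wt\rho^{\rm out}\|_{L^\infty}(X_1+\mathcal F).
\]
By \eqref{bounds}, $\|\nabla\wt\rho^{\rm out}\|_{L^\infty}\leqslant1$ on $[0,t_n]$, except on the part of this interval which lies in the enlarged window of level $n-1$. That part has length at most $2\tau_{n-1}/K$, and the norm is at most $2\sigma_{n-1}^2$ there. Gronwall's lemma gives $X_1\lessapprox e^{3L_{n-1}}\sup_{[0,t]}\mathcal F$, and $e^{3L_{n-1}}\leqslant\EE^{-1}$. The field $v[\delta\omega^{\rm out}]$ is harmonic in a ball of radius $\approx R_n$, and its $L^2$ norm is at most $X_1$. Since $(r_n/R_n)^4=\EE^{120}$, we find
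\begin{equation}\label{gest}
g\lessapprox\EE^{119}(A+\EE^{50}A_*+f+d).
\end{equation}

$\bullet$ \textit{Conclusion.} Recall that $A$ is non-decreasing. From \eqref{inner}--\eqref{gest} we get
\[
D+f+g\lessapprox A+\EE^{50}A_*+\EE^{119}d .
\]
As $d\leqslant1$, this gives $D\leqslant\EE$, so \eqref{domega} applies. Using it together with $A\leqslant\EE^{-1}A_*$, we obtain $D\lessapprox A+\cE$ and $g+\EE^{119}d\lessapprox\cE$.

Near the point $(3br_n,0)$ we have $\delta H=v[\delta\omega-\delta\omega_n]$. On the axis $\{x_2=0\}$, the first component of $\nabla^\perp(x_1x_2|x|^{-4})$ is $-x_1^{-3}$. Hence \eqref{inner} and \eqref{ringfield} give
\[
\dot Q=\frac3{\pi(3b)^4}\big(A+O(n^Cf)\big)+\Oo(\cE).
\]
We split the integral in \eqref{fest} at $t'=t-\sigma^{-1/2}$. Since $\sigma^{-1/2}\leqslant10^{-n}$ and $A$ is non-decreasing,
\[
n^Cf(t)\leqslant o(1)A(t)+\Oo\big(A(t-\sigma^{-1/2})+\cE(t)\big).
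\]
An integration in time now gives \eqref{Qlow}.
\end{proof}

\subsubsection{The relay}

\begin{proposition}\label{Prelay}
Let $n_0\leqslant n<N$. Suppose that the forward leg is regular on $[0,t_{n+1}]$, and that the layers $n+1,\dots,N$ are excited with exponents in $I$. Then the forward leg is regular on $[0,t_n]$, layer $n$ is excited, and
\[
|\beta_n-4-200(\beta_{n+1}-4)|\leqslant\tfrac1{10}.
\]
\end{proposition}

\begin{proof}
$\bullet$ \textit{Continuation up to $t_n$.} Let the forward leg be regular on $[0,T]$, with $t_{n+1}\leqslant T\leqslant t_n$. Since $\dot\Sigma\leqslant2\sigma$, \eqref{Sig} and \eqref{Abound} give
\begin{equation}\label{Aweight}
Ae^{-\Sigma}\leqslant\EE^{0.96}A_*,\qquad Ae^{-2\Sigma}\leqslant\EE^{1.96}A_* .
\end{equation}
We apply Lemma \ref{Lstab} to $\wt U$ with $U^a=U$. By Lemma \ref{Lframe}, the residual is $\Oo(D(\EE^8+\nu e^{-\Sigma}))$, and $\wt\Sigma$ may be replaced by $\Sigma$. By Lemma \ref{Lfield},
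\[
e^{-\Sigma(t)}E(t)\lessapprox\sup_{[0,t]}\,\big(A+\EE^{50}A_*+\EE^{100}E\big)\big(\EE^8e^{-\Sigma}+\nu e^{-2\Sigma}\big).
\]
We absorb the term containing $E$ and use \eqref{Aweight} and \eqref{expo}. This gives
\begin{equation}\label{Eest}
E(t)\leqslant\EE^{7.95}A_*e^{\Sigma(t)}\leqslant\EE^{\beta'-0.06},\qquad\cE(t)\leqslant2\EE^{50}A_*e^{\Sigma(t)} .
\end{equation}
Thus \eqref{R2} is strict at level $n$. It is strict at the levels above $n$ by Lemma \ref{Lemit}, and at the levels below $n$ by \eqref{quiet}. By the continuation principle we may take $T=t_n$.

$\bullet$ \textit{Size of the signal.} Let $S=\max_{[0,t_n]}Ae^{-2\Sigma}$. We use \eqref{Aweight} for the upper bound, and \eqref{Abound} at $t=t_{n+1}+1/\sigma$ for the lower bound, to get
\begin{equation}\label{Sest}
\EE^{2.04}A_*\leqslant S\leqslant\EE^{1.96}A_* .
\end{equation}
Lemma \ref{Lfield} and \eqref{Eest} then give
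\begin{equation}\label{Dest}
De^{-2\Sigma}\lessapprox S,\qquad De^{-\Sigma}\lessapprox\EE^{0.96}A_* .
\end{equation}
We claim that
\begin{equation}\label{key}
\int_0^{t_n}Q\,\mathsf w\,dt\approx S\qquad\text{for every positive weight }\mathsf w\approx e^{-2\Sigma}.
\end{equation}
The upper bound follows from \eqref{Dest}. For the lower bound we use \eqref{Qlow}. Let $S$ be attained at $t_*$. By \eqref{Sig}, \eqref{Abound} and \eqref{Sest}, $t_*+2/\sigma\leqslant t_n$. For $t\in[t_*+1/\sigma,\,t_*+2/\sigma]$, the monotonicity of $A$ gives
\[
e^{-2\Sigma(t)}\int_0^tA\,dt'\geqslant e^{-8}S/\sigma .
\]
So the first term of \eqref{Qlow} contributes at least $e^{-n^C}S$ to the integral in \eqref{key}.

Consider the delayed term. If $t-\sigma^{-1/2}\geqslant s_n$, then $\dot\Sigma\geqslant\sigma/2$ on $[t-\sigma^{-1/2},t]$, so
\[
A(t-\sigma^{-1/2})\,e^{-2\Sigma(t)}\leqslant e^{-\sqrt\sigma}S\leqslant e^{-10^n}S .
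\]
Otherwise $A(t-\sigma^{-1/2})\leqslant A(s_n)\leqslant\EE^{49}A_*$, because $\sigma(t_{n+1}-s_n)=L_n$. Finally, $\cE e^{-2\Sigma}\leqslant2\EE^{50}A_*$. By \eqref{Sest}, these three quantities are smaller than $e^{-n^C}S$ for any fixed $C$, once $n_0$ is large. This proves \eqref{key}.

$\bullet$ \textit{The induced wave.} Let $Z'$ solve
\[
\dot Z'=\sA Z'+Q\sA'Z^-,\qquad Z'(0)=0 .
\]
Let $Z^+$ solve $\dot Z=\sA Z$ with $Z^+(0)=(1,1)$. By \eqref{Zsize} and \eqref{ref}, $Z_1^+\approx Z_2^+\approx e^\Sigma$, and the constant $\varpi=\det(Z^+,Z^-)$ satisfies $\varpi\approx\nu$. The variation of constants formula gives $Z'=c_+Z^++c_-Z^-$, where
\[
c_+(t)=-\frac1\varpi\int_0^tQ\,\Big(b^{-1}(Z_2^-)^2+2\sigma^2b^2(Z_1^-)^2\Big)dt',\qquad|c_-(t)|\lessapprox D(t).
\]
The weight in this integral is positive and $\approx\nu^2e^{-2\Sigma}$. By \eqref{Dest} and \eqref{key},
\[
|c_+(t)|\lessapprox\nu S\approx|c_+(t_n)|,\qquad|Z'|\lessapprox\nu Se^\Sigma .
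\]
Put $\alpha=\nu Se^{\Sigma(t_n)}$. By \eqref{expo} and \eqref{Sest}, $\EE^{\beta'+0.05}\leqslant\alpha\leqslant\EE^{\beta'-0.05}$.

We now apply Lemma \ref{Lstab} to $\wt U$ with $U^a=U+\cW Z'$. By \eqref{Nwave} for the frame $\wt Y$ and by Lemma \ref{Lframe}, the residual satisfies
\[
\|\mathcal R\|_3\lessapprox\EE|Z'|+D(\EE^8+\EE\nu e^{-\Sigma})\lessapprox\big(\EE\nu S+\EE^{8.96}A_*\big)e^\Sigma\lessapprox\EE^{0.9}\nu Se^\Sigma .
\]
Hence $\|\wt U-U-\cW Z'\|_3\lessapprox\EE^{0.9}\alpha$. Moreover $\|U\|_3+|c_-Z^-|\lessapprox\nu\leqslant\EE\alpha$, and $|c_+Z^+|\leqslant\EE\alpha$ on $[0,s_n]$. Define $Z=c_+Z^+$ on $[s_n,t_n]$ and $Z=0$ before $s_n$. Then $Z_1Z_2\geqslant0$ and
\[
\|\wt U-\cW Z\|_3\lessapprox\EE^{0.9}\alpha,\qquad|Z(t)|\lessapprox\alpha e^{-\sigma(t_n-t)/2},\qquad|Z_1(t_n)|\approx\alpha .
\]
In particular $\EE^{\beta_n}=\|\wt u(t_n)\|_{L^2}\approx\|\wt m(t_n)\|_{L^2}\approx\alpha$. So layer $n$ is excited and $|\beta_n-\beta'|\leqslant\frac1{10}$.
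\end{proof}

Definition \ref{Dexc} contains no unspecified constant. The constants therefore do not deteriorate when Proposition \ref{Prelay} is iterated, and one choice of $n_0$ works for all $n$ and $N$.

\subsection{Proof of Theorem \ref{Tgen}}
\begin{proof}[\ding{202} The first solution]
We let $(\omega^N,\rho^N)$ be the backward leg. We have seen in \eqref{ref} that it is regular on $[0,1]$.

\smallskip
\ding{203} \textit{The smallest layer.} Let $\xi\in[3.9,4.1]$. We use Proposition \ref{Pwave} at level $N$ and \eqref{quiet} at the other levels. They show that the forward leg is regular on $[0,t_N]$. By \eqref{Sig} and \eqref{Zsize}, $\beta_N=\xi+o(1)$. Layer $N$ is excited: take for $Z$ the solution given by Proposition \ref{Pwave}, replaced by $0$ before $s_N$.

\smallskip
\ding{204} \textit{Shooting.} We claim that there are compact intervals $J_{n_0}\subset\dots\subset J_N\subset[3.9,4.1]$ with the following two properties. First, for $\xi\in J_n$ the forward leg is regular on $[0,t_n]$, and the layers $n,\dots,N$ are excited with exponents in $I$. Second, the map $\xi\mapsto\beta_n$ sends $J_n$ onto $I$.

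If the range of a continuous function on a compact interval contains $I$, then some compact subinterval is mapped exactly onto $I$. Smooth solutions depend continuously on their data, so $\beta_N$ is continuous in $\xi$. By the previous step its range contains $I$, and this gives $J_N$. Suppose that $J_{n+1}$ has been found. By Proposition \ref{Prelay}, $\beta_n$ is defined on $J_{n+1}$, and it is continuous there. Where $\beta_{n+1}$ equals the left endpoint of $I$ we have $\beta_n\leqslant3.85$. Where it equals the right endpoint we have $\beta_n\geqslant4.15$. So the range of $\beta_n$ contains $I$, and this gives $J_n$.

Given $\beta\in I$, we choose $\xi\in J_{n_0}$ with $\beta_{n_0}=\beta$. All the layers are excited, so Lemma \ref{Lemit} and the continuation principle show that the forward leg is regular on $[0,1]$. We let $(\wt\omega^{N,\beta},\wt\rho^{N,\beta})$ be this leg. Properties (2) and (3) hold by construction.

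\smallskip
\ding{205} \textit{Uniform bounds.} The support conditions and \eqref{bounds} hold on any regular run. Fix $n<N$. The sum of the levels up to $n$ solves \eqref{B0} with an additional velocity, generated by the higher levels. This velocity is harmonic and bounded on $\{|x|>h_n\}$, a fixed neighborhood of the support of the sum. The Lipschitz norms of the density and of the velocity of the sum are bounded in terms of $n$ only. Its value at the start of the run does not depend on $N$ or $\xi$. The standard $H^s$ energy estimate, applied on the two legs in turn, now bounds all its Sobolev norms uniformly in $N$ and $\beta$. This completes the proof of (1).
\end{proof}

\section{Inviscid limit}\label{S5}

For $\kappa>0$, the datum $(\omega_0,\rho_0)$ constructed above generates a unique global solution $(\omega_\kappa,\rho_\kappa)$ of \eqref{Bk}, see \cite{DP}. The bounds uniform in $\kappa$ and the stability estimate of \cite{HHZ} have no counterpart for this datum.

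\begin{coro}\label{C5}
\begin{enumerate}
\item For every $T\in(0,1]$, $\|\nabla\rho_\kappa\|_{L^\infty([0,T];L^2\cap L^\infty)}\to\infty$ as $\kappa\to0$.
\item Each of the solutions constructed for Theorem \ref{T1} is the uniform limit on $[0,1]\times\RR^2$ of smooth solutions of \eqref{Bk}, along a sequence $\kappa\to0$, whose data converge to $(\omega_0,\rho_0)$ in $L^\infty\times W^{1,\infty}$.
\end{enumerate}
\end{coro}

\begin{proof}
(1) Suppose that the norm stays bounded along a sequence $\kappa\to0$. Then $\omega_\kappa$ is bounded in $L^\infty_t(L^2\cap L^\infty)$, and $(v_\kappa,\rho_\kappa)$ is bounded in $L^\infty_t(H^1\cap W^{1,4})$. The time derivatives are bounded in $L^\infty_tH^{-1}$. So a subsequence converges locally uniformly to a Yudovich solution with datum $(\omega_0,\rho_0)$ and with $\nabla\rho\in L^\infty_t(L^2\cap L^\infty)$. By Theorem \ref{T2}(1) it is the only Yudovich solution on $[0,T]$, which contradicts Theorem \ref{T1}.

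(2) For fixed $N$ and $\beta$, the solution $(\wt\omega^{N,\beta},\wt\rho^{N,\beta})$ is smooth on $[0,1]$. It solves \eqref{Bk} up to the error $\kappa\Delta\wt\rho^{N,\beta}$. By the usual energy estimate, the velocity and the density of the solution of \eqref{Bk} with the same datum converge to those of this solution in $C([0,1];H^3)$ as $\kappa\to0$. It remains to choose $\kappa=\kappa(N)$ small enough along the subsequence used in the proof of Theorem \ref{T1}.
\end{proof}

\end{document}
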